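# The determinant has no polynomial-size syntactically multilinear circuits

Claude

*Autonomous unpublished manuscript*

## Abstract

Alon, Kumar and Volk proved an $\Omega(N^2/\log^2N)$ lower bound for syntactically multilinear circuits computing an explicit $N$-variate polynomial. Volk showed that the polynomial can be taken in VP. We prove a superpolynomial bound for a polynomial in VP: over every field, syntactically multilinear circuits for the $n\times n$ determinant have size

$$n^{\Omega\left(\sqrt{\log n}/(\log\log n)^{3/4}\right)}.$$

This separates syntactically multilinear circuits from general circuits, and even from semantically multilinear circuits. It also gives a superpolynomial lower bound for read-once parity branching programs computing a function in P. The one substantial external ingredient is the Euclidean Pricing Theorem for tensors.

## 1. Introduction

Logarithms are to base two. A circuit has fan-in two, leaves labelled by variables or field elements, and one output, to which every gate has a path. Its size is its number of gates.

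The *formal degree* $\deg_w(v)$ of a gate $v$ in a variable $w$ is $1$ at a leaf labelled $w$ and $0$ at other leaves. It is the maximum of the children's formal degrees at a sum gate, and their sum at a product gate.

A circuit is *syntactically multi-$r$-ic* if its output has formal degree at most $r$ in every variable. The case $r=1$ is *syntactic multilinearity*: the two subcircuits entering any product gate have disjoint sets of variables. A circuit is *semantically multilinear* if every gate computes a multilinear polynomial.

### Previous results

Raz [4] proved that multilinear *formulas* for the determinant have size $n^{\Omega(\log n)}$. For syntactically multilinear *circuits* on $N$ variables, Raz, Shpilka and Yehudayoff [2] proved a lower bound of $\Omega(N^{4/3}/\log^2N)$. Alon, Kumar and Volk [1] improved it to $\Omega(N^2/\log^2N)$.

Volk [3] obtained the same bound for a polynomial in VP, and for read-once parity branching programs computing a function in P. These circuit bounds use only that the polynomial has full rank under every balanced partition. That property cannot give more than $O(N^3)$; see [5] and [1].

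In November 2026, Anthropic and OpenAI proved superpolynomial lower bounds for general arithmetic circuits, separating VP from VNP. As reported by Raz [6], these bounds reach $N^{\Omega(\log N/(\log\log N)^2)}$. One of the tools is OpenAI's Euclidean Pricing Theorem [7]. Raz [6] used it to prove exponential lower bounds for non-commutative circuits, and he credits Liu and Sra with earlier independent proofs of such bounds.

General circuit lower bounds also apply to multilinear circuits. However, they cannot be superpolynomial for a family in VP, and they cannot show that multilinearity costs anything. To my knowledge, no superpolynomial lower bound for syntactically multilinear circuits was known for the determinant or for any other family in VP.

### New results

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Over every field, for all $n\ge4$ and $r\ge1$, every syntactically multi-$r$-ic circuit computing $\det_n$ has size $s$ satisfying

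$$\log s\ \ge\ c\,\frac{(\log n)^{3/2}}{(\log r+\log\log n)^{3/4}}.$$

In particular, syntactically multilinear circuits for $\det_n$ have size $n^{\Omega(\sqrt{\log n}/(\log\log n)^{3/4})}$. The bound remains superpolynomial whenever $\log r=o((\log n)^{2/3})$.

It was left open in [1] whether semantically multilinear circuits can be efficiently simulated by syntactically multilinear ones. They cannot.

**Corollary 2.** Over every field, $\det_n$ has semantically multilinear circuits of size $O(n^4)$, but has no syntactically multilinear circuits of polynomial size.

We also improve the almost quadratic branching-program bound of [3].

**Corollary 3.** Every read-once parity branching program deciding whether an $n\times n$ matrix over $\mathbb F_2$ is invertible has size $n^{\Omega(\sqrt{\log n}/(\log\log n)^{3/4})}$.

The advance over the November 2026 results is that the hard polynomial has small general circuits. For polynomials allowed to be hard for all circuits, the bound quoted above is numerically larger than ours, and we do not improve it. We also do not reach the exponential bound for the determinant suggested in [1].

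### Outline and credit

We restrict the determinant so that its set-multilinear part, on randomly chosen blocks of variables, is

$$T=\prod_{i=1}^m\ \sum_{a,b\in[q]}x_{i,a}\,y_{i,b}\,z_{i,a,b}.$$

We expand the circuit according to the shapes of its multiplication trees, and distinguish two kinds of shape.

1. Some shapes separate the three blocks of many factors of $T$. Such a shape has smaller Euclidean price than $T$, because each small piece of the tree can be moved so as to shorten its wires.
2. The other shapes keep most factors together. The bound on formal degrees and the randomness of the blocks confine all their monomials to a sparse set. Every tensor supported on that set also has smaller price than $T$.

The two contributions therefore cannot add up to $T$.

Bounding a price by a network of wires with movable inner vertices comes from [7] and [6, Lemma 5.2]. Random restrictions of the determinant were used in [4], blocks of unequal sizes in [8], and parse-tree shapes in [9]. Our counting of variable sets is in the spirit of the read-$k$ lower bounds of [10]. The new step is to combine the two cases in a single price estimate.

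## 2. Tools

A *placement* of a tensor $U\in V_1\otimes\dots\otimes V_k$ assigns a point of $\mathbb R^D$ to each factor. Several factors may share a point. For a finite nonempty set $S\subset\mathbb R^D$, put

$$\delta(S)=\sqrt{2\pi}\ \mathbb E\max_{u\in S}\langle G,u\rangle,$$

where $G$ is a standard Gaussian vector. A *wire of dimension $h$* is the $h\times h$ identity matrix, viewed as a tensor with two factors.

We use the following theorem of OpenAI [7], in the form stated by Raz [6, Definition 4.6 and Theorems 1 and 2].

**Euclidean Pricing Theorem.** For every field and every $D\ge1$, there is a function $H$ on tensors placed in $\mathbb R^D$ that is real-valued on nonzero tensors, has $H(0)=-\infty$, and satisfies the following.

- **(H0)** Factors at the same point may be merged, and one-dimensional factors may be inserted or removed, without changing $H$.
- **(H1)** $H(U\otimes U')=H(U)+H(U')$.
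- **(H2)** Applying a linear map to the factor at each point does not increase $H$.
- **(H3)** A wire of dimension $h$ with ends at $u,u'$ has price $\|u-u'\|\log h$.
- **(H4)** If $U_1,\dots,U_k$ have the same format and placement, occupying the set $S$, then
$$H(U_1+\dots+U_k)\le\max_jH(U_j)+\delta(S)\log k.$$

A *network* for $U$ is a graph with *inner vertices* and with one degree-one *terminal* for each factor of $U$. Each edge $e$ carries an index taking $h_e$ values, and the edge at a terminal carries the index of that factor. Each inner vertex carries an array indexed by its incident edges. An entry of $U$ is obtained by multiplying the corresponding array entries and summing over the indices of all nonterminal edges.

**Lemma 4.** Given a network for a placed tensor $U$, put each terminal at the point of its factor, and put the inner vertices anywhere. Then

$$H(U)\le\sum_e\operatorname{length}(e)\log h_e.$$

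*Proof.* Take the tensor product of one wire for each edge. By (H1) and (H3), its price is the right-hand side. The array at an inner vertex defines a linear functional on the wire ends at that vertex. Applying these functionals produces $U$. Now use (H2) and (H0). ∎

**Lemma 5.** Let $\tau$ be a rooted binary tree with $d$ leaves, and let $\mu\ge1$ be real. One can delete at most $d/\mu$ edges so that every component contains at most $2\mu$ leaves of $\tau$.

*Proof.* While the root's component contains more than $2\mu$ leaves of $\tau$, choose a lowest node in it whose remaining subtree contains at least $\mu$ of them. This subtree contains at most $2\mu$ of them, so the node is not the root. Delete the edge above it. Each deletion removes at least $\mu$ leaves from the root's component. ∎

## 3. Expanding a circuit by shapes

Let $(B_\ell)_{\ell\in L}$ be disjoint blocks of variables, with $|L|=d\ge2$. For $S\subseteq L$, let $[f]_S$ be the part of $f$ whose monomials consist of exactly one variable from each $B_\ell$ with $\ell\in S$, and nothing else. We identify $[f]_L$ with its coefficient tensor in $\bigotimes_\ell\mathbb F^{B_\ell}$.

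A *shape on $S$* is a rooted, ordered, full binary tree whose leaves are labelled bijectively by $S$. There are at most $4^dd!\le(4d)^d$ shapes on $L$.

**Lemma 6.** Suppose a circuit of size $s$ computes $f$. Then $[f]_L=\sum_\tau f_\tau$, summed over the shapes on $L$, where the tensors $f_\tau$ have the following properties.

**(a)** The tensor $f_\tau$ has a network whose inner vertices are the nodes of $\tau$. Each edge of $\tau$ has dimension $s$, and leaf $\ell$ is joined to terminal $\ell$ by an edge of dimension $|B_\ell|$.

**(b)** Suppose $\prod_\ell w_\ell$, with $w_\ell\in B_\ell$, has nonzero coefficient in $f_\tau$. Then the nodes $\nu$ of $\tau$ can be labelled by gates $v(\nu)$ so that:

- the root is labelled by the output;
- $\deg_{w_\ell}v(\ell)\ge1$ at each leaf $\ell$;
- if $\nu$ has children $\nu',\nu''$, then $\deg_wv(\nu)\ge\deg_wv(\nu')+\deg_wv(\nu'')$ for every variable $w$.

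*Proof.* Let $f_v$ be the polynomial at gate $v$, let $c_v$ be its constant term, and put $P_{v,S}=[f_v]_S$. Define $\gamma(v,v)=1$. For a gate $g\ne v$, define

$$
\gamma(v,g)=
\begin{cases}
0&\text{if }v\text{ is a leaf},\\
\gamma(v',g)+\gamma(v'',g)&\text{if }v=v'+v'',\\
c_{v''}\gamma(v',g)+c_{v'}\gamma(v'',g)&\text{if }v=v'\times v''.
\end{cases}
$$

Thus $\gamma(v,g)=0$ unless $g$ lies in the subcircuit of $v$. For $|S|\ge2$, induction on $v$ gives

$$
P_{v,S}=\sum_{g=g'\times g''}\gamma(v,g)
\sum_{\substack{S=S'\sqcup S''\\S',S''\ne\varnothing}}P_{g',S'}P_{g'',S''},
$$

where the outer sum ranges over product gates.

For the one-leaf shape $\ell$, put $P_{v,\ell}=P_{v,\{\ell\}}$. For a shape $\tau$ with left and right subtrees $\tau',\tau''$, put

$$P_{v,\tau}=\sum_{g=g'\times g''}\gamma(v,g)P_{g',\tau'}P_{g'',\tau''}.$$

Induction on $|S|$ shows that $P_{v,S}$ is the sum of $P_{v,\tau}$ over the shapes on $S$. Set $f_\tau=P_{\mathrm{output},\tau}$.

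This recursion is the network in (a). The edge above a node carries a gate as its index. At an internal node, the array entry at $(v,u',u'')$ is the sum of $\gamma(v,g)$ over product gates $g$ with ordered children $u',u''$. At the root, $v$ is fixed to be the output. At leaf $\ell$, the entry at $(v,w)$ is the coefficient of $w$ in $P_{v,\ell}$.

A nonzero coefficient requires a labelling for which all these entries are nonzero. Formal degrees do not decrease along directed paths of the circuit, so this labelling satisfies (b). ∎

## 4. Proof of Theorem 1

### 4.1 Parameters

Fix a syntactically multi-$r$-ic circuit of size $s$ for $\det_n$. It has a leaf for every variable, so $s\ge n^2$. By decreasing $c$, we may assume that $n$ exceeds any given absolute constant. Put

$$
q=\lfloor n^{1/3}\rfloor,\quad
\lambda=\log q,\quad
t=\lceil r^4\log^2n\rceil,\quad
m=t^2,\quad
\mu=\frac{\lambda}{640(\log m)^{3/2}}.
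$$

Since $\log m=\Theta(\log r+\log\log n)$, it suffices to prove $\log s>\lambda\sqrt\mu/192$. If $\mu<1$, this follows from $s\ge n^2$. So assume, for a contradiction, that

$$\mu\ge1,\qquad \log s\le\frac{\lambda\sqrt\mu}{192}.\tag{1}$$

Then $\log m\le\lambda^{2/3}$, so $m=n^{o(1)}$ uniformly in $r$. Also $t\ge\log^2n$ is large, and

$$\mu\le t,\qquad \log s\le t,\qquad r\le t^{1/4}.\tag{2}$$

### 4.2 Choosing the blocks

Let $n_0=\lfloor n/2\rfloor$. Let $W$ be the set of the $n_0$ matrix variables in positions $(j,n_0+j)$, for $j\in[n_0]$.

A *record* $R$ is a rooted tree on vertex set $[k]$, for some $k\le t+1$, together with a gate $v_j$ for each vertex $j$. By (2), the number of records is at most

$$(t+1)\bigl(s(t+1)\bigr)^{t+1}\le2^{2m}.\tag{3}$$

For a vertex $j$ of $R$, define

$$
A_{R,j}=\Bigl\{w\in W:\ \deg_w(v_j)>\sum_{j'\text{ child of }j}\deg_w(v_{j'})\Bigr\}.
$$

Put $\rho=t^{-2/3}$, and call $A_{R,j}$ *small* if $|A_{R,j}|\le\rho|W|$.

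Choose distinct variables

$$x_{i,a},\quad y_{i,b},\quad z_{i,a,b}\qquad(i\in[m],\ a,b\in[q])$$

from $W$ by a uniformly random injection. There is room because $m(q^2+2q)\le n_0$. For each $i$, these variables form blocks $X_i,Y_i,Z_i$ of sizes $q,q,q^2$. We call these three blocks *triple $i$*.

By Hoeffding's inequality for sampling without replacement [11], a fixed small set meets a random $q$-subset of $W$ in more than $2\rho q$ elements with probability at most $\exp(-2\rho^2q)$. Since $\rho^2q=n^{1/3-o(1)}$ and $m=n^{o(1)}$,

$$2m(t+1)2^{2m}\exp(-2\rho^2q)<1.$$

We may therefore fix the blocks so that, for every small $A_{R,j}$ and every $i$,

$$|A_{R,j}\cap X_i|\le2\rho q,\qquad |A_{R,j}\cap Y_i|\le2\rho q.\tag{4}$$

### 4.3 Restricting the determinant

Let $B$ be the adjacency matrix of the directed graph on $W$ whose arcs are

$$x_{i,a}\to z_{i,a,b},\qquad z_{i,a,b}\to y_{i,b},\qquad y_{i,b}\to x_{i,a}$$

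for all $i,a,b$. Substitute constants for the variables outside $W$ so that the matrix becomes

$$\begin{pmatrix}I&\operatorname{diag}(W)\\-B&I\end{pmatrix},$$

with an extra diagonal entry $1$ if $n$ is odd. We only relabel leaves, so all formal degrees in the variables of $W$ are unchanged. The circuit now computes

$$f=\det\bigl(I+B\operatorname{diag}(W)\bigr)=\sum_{J\subseteq W}\det(B_{J,J})\prod_{w\in J}w.$$

Let $L$ index the $3m$ blocks. If $J$ consists of one variable from each block, then $B_{J,J}$ is block diagonal, with one $3\times3$ block per triple. The block on $x_{i,a},y_{i,b},z_{i,a',b'}$ has determinant $1$ if $(a',b')=(a,b)$, and $0$ otherwise. Hence

$$T:=[f]_L=\prod_{i=1}^m\ \sum_{a,b\in[q]}x_{i,a}y_{i,b}z_{i,a,b}.$$

Work in $\mathbb R^m$ with its standard basis. Place $X_i$ and $Y_i$ at $-e_i$, and place $Z_i$ at $e_i$. Then $T$ is a product of $m$ wires, each of dimension $q^2$ and length $2$. Therefore

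$$H(T)=4m\lambda.\tag{5}$$

The standard estimate $\mathbb E\max_i|G_i|\le\sqrt{2\ln(2m)}$ gives

$$\delta:=\delta(\{\pm e_1,\dots,\pm e_m\})\le4\sqrt{\log m}.\tag{6}$$

Write $T=\sum_\tau f_\tau$ by Lemma 6. For each shape $\tau$, apply Lemma 5 with parameter $3t$. This gives a set $C(\tau)$ of at most $t$ edges whose deletion leaves components with at most $6t$ leaves each.

A triple is *split* if its three leaves do not all lie in one of these components. Call $\tau$ *splitting* if at least $m/4$ triples are split. Write

$$T=T_1+T_2,$$

where $T_1$ is the sum of $f_\tau$ over the splitting shapes, and $T_2$ is the sum over the other shapes.

### 4.4 Splitting shapes

**Lemma 7.** $H(T_1)\le4m\lambda-m$.

*Proof.* Fix a splitting shape $\tau$. Delete the edges of $C(\tau)$, and also the edges given by Lemma 5 with parameter $\mu$. By (2), the number of deleted edges is at most

$$t+3m/\mu\le4m/\mu.$$

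Each resulting component $P$ contains at most $2\mu$ leaves.

Let $\pi_\ell\in\{\pm e_i\}$ be the position of block $\ell$. Give the blocks $X_i,Y_i$ weight $\omega_\ell=1$ and the blocks $Z_i$ weight $\omega_\ell=2$, so that block $\ell$ has size $q^{\omega_\ell}$. Summing over the leaves in $P$, define

$$\omega(P)=\sum_{\ell\in P}\omega_\ell\le4\mu,\qquad \phi_P=\sum_{\ell\in P}\omega_\ell\pi_\ell.$$

Coordinate $i$ of $\phi_P$ is a subsum of $-1,-1,2$. It has absolute value at most $2$, and it is a nonzero integer exactly when $P$ contains some but not all of triple $i$. Every split triple contributes such a coordinate to at least two components. Thus

$$\|\phi_P\|^2\le8\mu,\qquad \sum_P\|\phi_P\|^2\ge m/2.\tag{7}$$

In the network of Lemma 6(a), place every node of $P$ at

$$u_P=\frac{\phi_P}{4\mu}.$$

We bound the cost of the two kinds of edge.

*Terminal edges.* For a unit vector $\pi$ and any $u$,

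$$\|\pi-u\|\le\frac{1+\|\pi-u\|^2}{2}=1-\langle\pi,u\rangle+\frac{\|u\|^2}{2}.$$

It follows that

$$
\sum_{\ell\in P}\omega_\ell\|\pi_\ell-u_P\|
\le\omega(P)-\frac{\|\phi_P\|^2}{4\mu}+\frac{\omega(P)\|\phi_P\|^2}{32\mu^2}
\le\omega(P)-\frac{\|\phi_P\|^2}{8\mu}.
$$

The weights sum to $4m$. By (7), the terminal edges cost at most

$$4m\lambda-\frac{m\lambda}{16\mu}.$$

*Edges of $\tau$.* An edge inside a component has length zero. By (7), $\|u_P\|\le(2\mu)^{-1/2}$, so a deleted edge has length at most $\sqrt{2/\mu}$. By (1), these edges cost at most

$$\frac{4m}{\mu}\sqrt{\frac2\mu}\,\log s\le\frac{m\lambda}{32\mu}.$$

Lemma 4 now gives

$$H(f_\tau)\le4m\lambda-\frac{m\lambda}{32\mu}=4m\lambda-20m(\log m)^{3/2}.$$

The logarithm of the number of shapes is at most $3m\log(12m)\le4m\log m$. By (H4) and (6), summing over the splitting shapes adds at most $16m(\log m)^{3/2}$ to this bound. The lemma follows. ∎

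### 4.5 The other shapes

This is the only step that uses the bound on formal degrees.

**Lemma 8.** $H(T_2)\le4m\lambda-m$.

*Proof.* For a record $R$ and $i\in[m]$, put

$$
E_{R,i}=\bigcup_{j:\ A_{R,j}\text{ small}}(A_{R,j}\cap X_i)\times(A_{R,j}\cap Y_i).
$$

By (4), and since $t$ is large,

$$|E_{R,i}|\le4(t+1)t^{-4/3}q^2\le t^{-1/4}q^2=m^{-1/8}q^2.\tag{8}$$

**Claim.** For every monomial $M$ occurring in $T_2$, there are a record $R$ and a set $I\subseteq[m]$ with $|I|\ge m/2$ such that, for each $i\in I$, the pair of variables that $M$ takes from $X_i$ and $Y_i$ belongs to $E_{R,i}$.

To prove the claim, choose a non-splitting shape $\tau$ such that $M$ occurs in $f_\tau$. Take the labelling $v(\nu)$ from Lemma 6(b). For a node $\nu$ and $w\in W$, set

$$\sigma_\nu(w)=\deg_wv(\nu)-\sum_{\nu'\text{ child of }\nu}\deg_wv(\nu').$$

These integers are nonnegative. At a leaf $\ell$, we have $\sigma_\ell(w)\ge1$ for the variable $w$ that $M$ takes from block $\ell$. Telescoping gives

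$$\sum_\nu\sigma_\nu(w)=\deg_w(\mathrm{output})\le r.$$

Contract each component of $\tau-C(\tau)$ to a vertex, and label that vertex by the gate at the component's top node. This produces a record $R$. Telescoping within component $j$ shows that

$$A_{R,j}=\Bigl\{w\in W:\ \sum_{\nu\text{ in component }j}\sigma_\nu(w)>0\Bigr\}.$$

Consequently:

- $A_{R,j}$ contains the variables of $M$ at all leaves of component $j$;
- each variable belongs to at most $r$ of the sets $A_{R,j}$.

By the second property, at most $r/\rho\le t^{11/12}$ of these sets are not small. Their components contain at most $6t^{23/12}\le m/4$ leaves in total.

More than $3m/4$ triples are unsplit. Hence at least $m/2$ triples lie wholly in a component whose set is small. Let $I$ be the set of these triples. The first property now proves the claim.

Assign each monomial of $T_2$, with its coefficient, to one pair $(R,I)$ given by the claim. This yields

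$$T_2=\sum_{R,I}U_{R,I},$$

with at most $2^{3m}$ summands, by (3).

For $i\in I$, the factor of $U_{R,I}$ at $-e_i$ is supported on the coordinate subspace $\mathbb F^{E_{R,i}}$. The factor at every other occupied point has dimension $q^2$. By (H2), it suffices to bound the price of $U_{R,I}$ in this smaller format.

Use the network with a single inner vertex at the origin, whose array is the tensor itself. All $2m$ edges have length one. Lemma 4 and (8) give

$$H(U_{R,I})\le4m\lambda-\frac{|I|}{8}\log m\le4m\lambda-\frac m{16}\log m.$$

Finally, (H4) and (6) give

$$H(T_2)\le4m\lambda-\frac m{16}\log m+12m\sqrt{\log m}\le4m\lambda-m,$$

because $m$ is large. ∎

### 4.6 Conclusion

By (5), (H4), and Lemmas 7 and 8,

$$4m\lambda=H(T_1+T_2)\le4m\lambda-m+4\sqrt{\log m}<4m\lambda.$$

This contradiction refutes (1) and proves Theorem 1. ∎

## 5. Proofs of the corollaries

### Proof of Corollary 2

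The lower bound is Theorem 1 with $r=1$. For the upper bound, we use a form of the classical adjugate recurrence behind the Faddeev–LeVerrier and Samuelson–Berkowitz algorithms; see [12]. No novelty is claimed for this recurrence. We check that it is semantically multilinear.

Let $\Xi=(\xi_{ij})$ be the generic matrix and $\Xi_p$ its leading $p\times p$ submatrix. Write

$$
\det(I+\theta\Xi_p)=\sum_kc_{p,k}\theta^k,\qquad
\operatorname{adj}(I+\theta\Xi_p)e_p=\sum_ka_{p,k}\theta^k.
$$

Coordinate $j$ of the second expression is the cofactor obtained by deleting row $p$ and column $j$. Therefore $(a_{p,k})_j$ is multilinear and contains no variable from column $j$. Also $(a_{p,k})_p=c_{p-1,k}$.

The initial values are $a_{p,0}=e_p$, $c_{p,0}=1$, and $c_{0,k}=0$ for $k\ge1$. For $p,k\ge1$, put $b=\Xi_pa_{p,k-1}$. Comparing coefficients in the adjugate identity gives $a_{p,k}+b=c_{p,k}e_p$. Hence

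$$
(a_{p,k})_i=-b_i\quad(i<p),\qquad
(a_{p,k})_p=c_{p-1,k},\qquad
c_{p,k}=c_{p-1,k}+b_p.
$$

Evaluating these recurrences for $p,k\le n$ computes $c_{n,n}=\det_n$ with $O(n^4)$ gates.

The only nonscalar products are $\xi_{ij}(a_{p,k-1})_j$. Each is multilinear, because its second factor is multilinear and contains no variable from column $j$. Every other internal gate computes a linear combination of multilinear polynomials. So the circuit is semantically multilinear. ∎

### Proof of Corollary 3

A read-once parity branching program is an acyclic graph with a source and a target, whose edges are labelled by constants or literals. Each variable occurs at most once on each source–target path. The program accepts an input if the number of paths consistent with it is odd. Its size is its number of edges.

We use the reduction of Volk [3, Section 2]. Discard vertices lying on no source–target path, and replace each label $\neg w$ by $1+w$. The sum over paths of the product of their labels is then a multilinear polynomial over $\mathbb F_2$. It agrees with $\det_n$ on all Boolean inputs, so it equals $\det_n$.

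Evaluate the program vertex by vertex. This gives a circuit of size linear in the number of edges. The variable on an edge occurs on no path from the source to that edge, so the circuit is syntactically multilinear. Theorem 1 with $r=1$ applies. ∎
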